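\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Definition}{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\emax}{\epsilon_{\max}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{Robust Estimation and Confidence Sets without\\ Contamination Bias in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study inference for the mean of a $d$-dimensional Gaussian with identity covariance under Huber contamination. In the worst case, a contamination proportion $\epsilon$ forces an estimation error of order $\epsilon$. When $\epsilon$ is unknown, confidence sets shrink only logarithmically in the sample size $n$, and those of efficient Statistical Query algorithms do not shrink at all.

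We show that in high dimensions all three barriers are confined to a negligible set of means. We give a polynomial-time estimator whose error is $\wt O(\sqrt{d/n})$ for $n\le d^2$, and $\wt O(n^{-1/6})$ for larger polynomial sample sizes, with no term in $\epsilon$. This holds for every $\epsilon\le0.05$ and every contamination distribution, at all means outside a set that fills a vanishing fraction of every ball of a fixed constant radius. The same rates hold for confidence sets that do not know $\epsilon$.

What matters is how precisely the contamination can be tuned to the mean. The bias disappears once the adversary's Euclidean uncertainty about the mean exceeds a constant multiple of $\epsilon$. It persists, for every estimator, when that uncertainty is below a constant multiple of $\epsilon/\sqrt{\log n}$.
\end{abstract}

\section{Introduction}

The mean of $N(\theta,I_d)$ can be estimated from $n$ observations with error of order $\sqrt{d/n}$, and a ball of that radius around the sample mean is a confidence set. Huber's model \cite{Hub} asks what is left of this when
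\begin{equation}\label{eq:huber}
X_1,\dots,X_n\overset{iid}\sim P_{\epsilon,\theta,Q}=(1-\epsilon)N(\theta,I_d)+\epsilon Q
\end{equation}
for an arbitrary distribution $Q$. Three barriers are known. First, the minimax estimation error is of order $\sqrt{d/n}+\epsilon$ \cite{CGR}, so no estimator is consistent when $\epsilon$ is constant. Second, suppose that only the bound $\epsilon\le0.05$ is known. Extending the univariate result of Luo and Gao \cite{LG}, Diakonikolas, Gao, Kane and Luo \cite{DGKL} proved that the optimal diameter of a confidence set is of order
\begin{equation}\label{eq:lograte}
\frac1{\sqrt{\log(n/d)}}+\frac1{\sqrt{\log(1/\epsilon)}}.
\end{equation}
Third, they proved that a Statistical Query (SQ) algorithm with subexponentially many queries needs the equivalent of $d^{\Omega(m)}$ samples to reach diameter $m^{-1/2}$, and they gave a matching algorithm.

Each of these lower bounds chooses $Q$ as a function of the exact value of $\theta$. A faulty instrument, a foreign population or an attacker may produce outliers of any shape, but it need not know the parameter exactly. This paper asks whether the barriers survive when $Q$ remains arbitrary and only its tuning to $\theta$ is imperfect.

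In high dimensions they do not. Let $\theta=\theta_0+\xi$, where $Q$ may depend on $\theta_0$ in any way and $\xi\sim N(0,\sigma^2I_d/d)$ is a perturbation of length about $\sigma$. The statistician knows neither $\theta_0$ nor $\xi$. For $\epsilon\le0.05$ and $\sigma$ at least a suitable constant, we construct, for each fixed integer $j\ge1$, a polynomial-time estimator with
\begin{equation}\label{eq:rate}
\|\wh\theta-\theta\|=\wt O\Big(\sqrt{d^j/n}+d^{-j/2}\Big).
\end{equation}
The right side contains no $\epsilon$. For $j=1$ and $n\le d^2$ it is, up to logarithms, the optimal rate for \emph{uncontaminated} data. For $n=d^m$ with $m\ge2$ fixed, the best $j$ gives $\wt O(d^{-m/6})$, against the $m^{-1/2}$ of \cite{DGKL}. The bound is a known number, so it is also the radius of a confidence ball.

The result has two readings that involve no prior on $\theta$. For every $(\epsilon,Q)$, the means at which \eqref{eq:rate} fails occupy a vanishing fraction of \emph{every} ball of radius $\sigma$. And at \emph{every} $\theta$, an adversary who builds $Q$ equivariantly from $n'$ clean observations of its own cannot spoil \eqref{eq:rate} unless $n'$ is of order $d$ or more.

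More generally, the perturbation only has to exceed a constant multiple of the upper bound on $\epsilon$. We prove that this is necessary up to a factor $\sqrt{\log n}$: below that scale every estimator has error of order $\epsilon$, in every dimension.

The proof treats the unknown perturbation as an instrumental variable. The direction of $\xi$ is a random direction as far as the outliers are concerned, yet the inliers are displaced along it. Multiplying the moments of the data by a linear function in this direction nearly cancels the outliers and keeps the inliers. Two difficulties remain. The statistician cannot identify $\xi$; we show that any polynomial with the same cancellation property leads to the same $\theta$. And the cancellation requires outliers to be filtered first, which would ordinarily make the surviving ones depend on $\xi$. We filter using only a random subspace, and prove that this controls the outliers in all directions.

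\subsection{Related Work}

\paragraph{High-Dimensional Robust Estimation.}
Polynomial-time estimators for \eqref{eq:huber} begin with \cite{DKK,LRV}; see the book \cite{DK}. We use the spectral filter from this literature, and the $O(\epsilon)$ estimator of \cite{DKPP} as a pilot. Consistency at constant $\epsilon$ has been obtained by restricting the form of the outliers, for example to mean shifts \cite{DIKL} or to the responses of a regression \cite{DGKPX}. We place no restriction on their form. The oblivious adversary of \cite{CHLLN} does not see the sample but does know $\theta$, and in the Bayesian problem of \cite{CDMM} the adversary sees the sample. We are not aware of an earlier result that removes the $\epsilon$ term for arbitrary $Q$.

\paragraph{Adaptive Confidence Sets.}
Besides \cite{LG,DGKL}, polynomial rates are known for univariate confidence intervals when the outliers are mean shifts \cite{WCG}. In nonparametric statistics, adaptation has been recovered by discarding a negligible set of parameters \cite{GN} or by allowing coverage to fail at a small fraction of points \cite{CLM}. Corollary~\ref{cor:cs} is in that spirit. Here discarding a negligible set improves the estimation rate as well.

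\paragraph{Sources of Ideas.}
Perturbing a worst-case instance is smoothed analysis \cite{ST}. That an adversary with imprecise knowledge can lose its power is a theme of coding theory \cite{DJL}. Locating an atom from Hermite moments is a variant of Prony's method, as used for Gaussian mixtures in \cite{HK,WY}; the algorithm of \cite{RNSS} extracts one component when a direction is supplied as side information. Sketching a tensor one mode at a time appears in \cite{Ahle}, and the iteration of matrix Khintchine inequalities in \cite{HP}.

\subsection{Paper Organization}

Section~\ref{sec:main} defines the model and states the upper and lower bounds. Section~\ref{sec:alg} describes the estimator and reduces its analysis to three propositions. The proofs are in the Appendix.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix or linear map, and $\|\cdot\|_F$ for the Frobenius norm of a tensor. For a tensor $T$ of order $u+v$, $\|T\|_{u|v}$ is the operator norm of its $d^u\times d^v$ flattening, and $T(g)$ is its contraction with $g$ in one mode. $\Sym$ denotes symmetrization, $\Pi_V$ the orthogonal projection onto $V$, and $B(\theta,r)$ a closed ball. The notation $\wt O$ hides powers of $\log n$.

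With $Z$ standard Gaussian and $\mathrm i=\sqrt{-1}$, the Hermite tensors are $H_m(x)=\bbE(x+\mathrm iZ)^{\otimes m}$. For a polynomial $q$, put $q^\sharp(x)=\bbE\,q(x+\mathrm iZ)$. Then $\bbE\,q^\sharp(\mu+Z)=q(\mu)$ for all $\mu$. Running times count arithmetic operations and eigenvector computations.

\section{Statistical Limits}\label{sec:main}

\subsection{Problem Setup}

\begin{Definition}[Contamination with Uncertainty $\sigma$]\label{def:model}
Fix $\epsilon$ and a distribution $Q_0$ on $\bbR^d$. Draw $\xi\sim N(0,\sigma^2I_d/d)$ and let $\theta=\theta_0+\xi$. Given $\xi$, the observations are
\[
X_i=\theta_0+x_i,\qquad x_1,\dots,x_n\overset{iid}\sim(1-\epsilon)N(\xi,I_d)+\epsilon Q_0 .
\]
In version \textup{(a)} the vector $\theta_0$ is fixed. In version \textup{(b)} the vector $\theta$ is fixed.
\end{Definition}

Given $\xi$, both versions are instances of \eqref{eq:huber}. In (a) the contamination is fixed and the mean is perturbed. In (b) the mean is fixed and the whole contamination is moved by one random shift. The case $\sigma=0$ is the usual minimax problem. The statistician is told only an upper bound $\emax$ on $\epsilon$.

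\subsection{Upper Bound}

\begin{Theorem}\label{thm:main}
For every integer $j\ge1$ there are constants $K$ and $C_*$, depending only on $j$, for which the following holds. Let $\emax\in(0,0.05]$, $\alpha\in(0,1/4)$, $L=\log(n/\alpha)$ and
\[
r=\frac{C_*L^{C_*}}{\emax^{2j}}\left(\sqrt{\frac{d^j}{n}}+\frac1{d^{j/2}}\right),
\]
and suppose $r\le\emax$. The estimator $\wh\theta$ of Section~\ref{sec:finite} runs in time polynomial in $n$ and satisfies
\[
\bbP\big(\|\wh\theta-\theta\|\le r\big)\ge1-\alpha
\]
in both versions of Definition~\ref{def:model}, for all $\epsilon\le\emax$, all $\sigma\ge K\emax$, all $Q_0$, and all values of the fixed vector.
\end{Theorem}

Take $\emax=0.05$ and $\alpha$ polynomially small in $n$. For $n\le d^2$, the choice $j=1$ gives $r=\wt O(\sqrt{d/n})$. For $n=d^m$ with $m\ge2$ fixed, take $j$ with $2j\le m\le2j+1$ if there is one, and otherwise $j=\lceil m/2\rceil$. This gives $r=\wt O(n^{-1/6})$, and $r=\wt O(n^{-1/4})$ when $m$ is an even integer.

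The next statement is entirely within model \eqref{eq:huber}.

\begin{Corollary}[Confidence Sets for Almost Every Mean]\label{cor:cs}
Let $\alpha,\eta\in(0,1/4)$, and apply Theorem~\ref{thm:main} with $\alpha\eta/(2\sqrt d)$ in place of $\alpha$. For every $\epsilon\le\emax$ and every $Q$, the set
\[
\big\{\theta:\ P_{\epsilon,\theta,Q}\big(\theta\in B(\wh\theta,r)\big)<1-\alpha\big\}
\]
occupies at most a fraction $\eta$ of the volume of every ball of radius at least $K\emax$.
\end{Corollary}

The radius depends on $\eta$ only through a power of $\log(1/\eta)$. Hence the exceptional fraction can be made $\exp(-d^c)$ at the price of a factor $d^{O(c)}$ in $r$.

\begin{Corollary}[Adversaries Who Learn from Data]\label{cor:adv}
Suppose $Q$ is computed, by an arbitrary translation-equivariant rule, from $n'$ observations of $N(\theta,I_d)$, and that the sample is then drawn from \eqref{eq:huber} with $\epsilon\le\emax$. If $n'\le d/(K\emax)^2$, the conclusion of Theorem~\ref{thm:main} holds at every $\theta$.
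\end{Corollary}

These gains do not require giving up the worst-case guarantee. Projecting $\wh\theta$ onto the ball of radius $C_0\emax$ around the pilot estimator of Lemma~\ref{lem:pilot} does not increase the error when the pilot succeeds. It also ensures error $O(\emax)$ at every $(\theta,Q)$.

\subsection{Lower Bound}

\begin{Theorem}\label{thm:lower}
Let $d\ge1$ and $n\ge2$, and consider any estimator in version \textup{(a)}.
\begin{enumerate}
\item[(i)] For $\epsilon=0$ and any $\sigma$, there is $\theta_0$ such that $\bbP(\|\wh\theta-\theta\|\ge c\sqrt{d/n})\ge0.4$, where $c>0$ is universal.
\item[(ii)] If $\epsilon\in(0,0.05]$ and $\sigma\le\epsilon/(100\sqrt{\log n})$, there are $\theta_0$ and $Q_0$ such that $\bbP(\|\wh\theta-\theta\|\ge\epsilon/4)\ge0.4$.
\end{enumerate}
\end{Theorem}

For constant $\emax$, Theorem~\ref{thm:main} is therefore rate optimal up to logarithms when $n\le d^2$. Its condition on $\sigma$ is optimal up to a factor of order $\sqrt{\log n}$. We do not close that gap, and we do not know the optimal rate for $n>d^2$. Theorem~\ref{thm:main} says nothing when $d$ is fixed, and its constants and logarithmic powers are not optimized.

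\section{An Instrumental Moment Algorithm}\label{sec:alg}

\subsection{Population-Level Analysis}

This subsection is informal and takes $j=1$. The functional $\cM(q)=\bbE\,q^\sharp(X)$ removes the Gaussian noise from the inliers:
\[
\cM(q)=(1-\epsilon)q(\theta)+\nu(q),
\]
where $\nu$ is the contribution of the outliers and is independent of $\xi$ in version (a). Consider the affine function $y^*(x)=\ip{\xi,x-\theta_0}/\|\xi\|^2$, which equals one at $\theta$. Computing $\nu(y^*q)$ contracts a moment tensor of $\nu$ with a random direction. If the tensor is not too large, this gains a factor $d^{-1/2}$. Thus
\begin{equation}\label{eq:ideal}
\cM(y^*q)\approx(1-\epsilon)q(\theta)\qquad\text{for all quadratics }q.
\end{equation}
Suppose we find some affine $y$, scalar $\lambda'$ and point $\vartheta$ with $\cM(yq)=\lambda'q(\vartheta)$ for all quadratics $q$. Evaluate $\cM(y^*y\cdot(x-\vartheta))$ in two ways. The property of $y$ gives zero, and \eqref{eq:ideal} gives approximately $(1-\epsilon)y(\theta)(\theta-\vartheta)$. So $\vartheta\approx\theta$ unless $y(\theta)$ is small. This is excluded if $y$ equals one at a pilot estimate and has slope $O(1/\sigma)$, because the pilot has error $O(\epsilon)\ll\sigma$.

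The size condition on $\nu$ can fail. If $Q_0=N(0,I_d+W)$ and most eigenvalues of $W$ are of constant size, then $W\xi$ is not small. Such outliers can be recognized by a quadratic statistic and removed. The removal must not depend on $\xi$, or the surviving outliers would no longer see a random direction. We therefore filter in a random subspace $U$, and estimate in $V=U^\perp$ with the instrument $\Pi_V\xi$.

\subsection{Finite-Sample Algorithm and Theoretical Guarantees}\label{sec:finite}

We use one known estimator.

\begin{Lemma}[Pilot]\label{lem:pilot}
There are a universal constant $C_0$ and a polynomial-time algorithm with the following guarantee. Given $n\ge C_0L^{C_0}d/\emax^2$ observations from \eqref{eq:huber} in dimension at most $d$, with $\epsilon\le\emax\le0.05$, it has error at most $C_0\emax$ with probability at least $1-e^{-L}$.
\end{Lemma}

For $\emax$ below an absolute constant this is \cite[Theorem 1.3]{DKPP}. Above that constant, the $O(1)$ error of the basic filter \cite[Chapter 2]{DK} suffices.

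Set $K=4000C_0j^{3/2}$. We may assume $\sigma=K\emax$: for larger $\sigma$, write $\xi$ as a sum of two independent Gaussians, condition on one, and absorb it into $\theta_0$ and $Q_0$. Put
\[
h=\frac{\sigma}{40j^{3/2}}=100C_0\emax,\qquad \Delta=\sqrt{d^j/n}+d^{-j/2}.
\]
From now on $C,C_1,C_2$ are constants depending only on $j$, and $f\lesssim g$ means $f\le CL^Cg$. ``With high probability'' means with probability at least $1-Ce^{-L}$. The constant $C_*$ is chosen last. The hypothesis $r\le\emax$ then makes $d/L$ and $n\emax^2/(d^jL^C)$ as large as we need. Note also that $\sigma\le C$.

For a polynomial $p(a+z)=\sum_{s=0}^j\ip{p_s,z^{\otimes s}}$ with symmetric coefficient tensors, define the seminorm
\[
|p|_a=\Big(\sum_{s=1}^jh^{2s}\|p_s\|_F^2\Big)^{1/2}.
\]

\medskip
\noindent\textbf{Algorithm 1 (one run).}
\begin{enumerate}
\item Let $k=\lfloor d/(400j^2)\rfloor$. Draw independent $k\times d$ matrices $G_0$ and $G_{m,b}$, $1\le b\le m\le2j$, with i.i.d.\ $N(0,1/k)$ entries. Let $U_0$ be the row space of $G_0$, and let $U_m$ be spanned by the rows of $G_{m,1},\dots,G_{m,m}$. Put $U=\sum_mU_m$ and $V=U^\perp$. Let $c_m\in U_m$ be the pilot computed from $(\Pi_{U_m}X_i)_i$.
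\item Set $w_i=1$ if $\|G_0(X_i-c_0)\|\le C_1\sqrt d$, and $w_i=0$ otherwise.
\item For $m=1,\dots,2j$, let $\cG_m=G_{m,1}\otimes\dots\otimes G_{m,m}$, and put
\[
\phi_i=\cG_mH_m(X_i-c_m),\qquad\tau_m=C_2L^{C_2}(1+d^m/n).
\]
While $\frac1n\sum_iw_i\phi_i\phi_i^\top$ has top eigenvalue greater than $2\tau_m$, take a top unit eigenvector $v$, set $s_i=\ip{v,\phi_i}^2$, and replace each positive $w_i$ by $w_i(1-s_i/\max_{i':w_{i'}>0}s_{i'})$.
\item For polynomials $q$ on $V$, define $\cM(q)=\frac1n\sum_iw_iq^\sharp(\Pi_VX_i)$. Let $a$ be the pilot computed from $(\Pi_VX_i)_i$. Repeat the following $\lceil\log_2n\rceil$ times. Among polynomials $y$ on $V$ with $\deg y\le j$, $y(a)=1$ and $|y|_a\le1$, minimize
\[
\Psi_a(y)=\sup\big\{\|\cM(yp\cdot(x-a))\|:\ \deg p\le j,\ p(a)=0,\ |p|_a\le1\big\}
\]
to additive accuracy $1/n$. Replace $a$ by $a+\cM(y\cdot(x-a))$.
\item Return $(V,a)$.
\end{enumerate}

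We run Algorithm 1 twice on the same data with independent matrices, and output
\[
\wh\theta=\operatorname*{argmin}_\vartheta\ \sum_{t=1,2}\|\Pi_{V^{(t)}}\vartheta-a^{(t)}\|^2 .
\]
Each pass of the loop in Step 3 sets a weight to zero. Step 4 minimizes the operator norm of a matrix that is linear in $y$, over a Euclidean ball. All tensors have at most $d^{2j+1}\le n^3$ entries. The running time is thus polynomial in $n$.

Let $I$ and $O$ index the inliers and outliers, and write $x_i=\xi+Z_i$ for $i\in I$. For weights $w$, define
\[
R_m(w)=\sup_{\|S\|_F\le1}\Big(\frac1n\sum_{i\in O}w_i\ip{S,H_m(x_i)}^2\Big)^{1/2}.
\]
This quantity is nondecreasing in $w$ and involves all $d$ coordinates. Although the filter sees only $U$, it controls $R_m$.

\begin{Proposition}[Filtering]\label{prop:filter}
With high probability, the final weights satisfy
\[
\lambda:=\frac1n\sum_{i\in I}w_i\in[0.88,1]\qquad\text{and}\qquad R_m(w)\lesssim1+\sqrt{d^m/n}\quad\text{for }0\le m\le2j.
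\]
\end{Proposition}

Write $\theta_V=\Pi_V\theta$. The next proposition is the rigorous form of \eqref{eq:ideal}.

\begin{Proposition}[Existence of an Instrument]\label{prop:instr}
Let $\delta=CL^C\sigma^{-2j}\Delta$ for a large enough $C$. With high probability there are $\beta_1,\dots,\beta_j\in V$ with $\|\beta_b\|\le2\sqrt j/\sigma$ such that $y^*(x)=\prod_{b=1}^j(1+\ip{\beta_b,x-\theta_V})$ satisfies
\begin{equation}\label{eq:instr}
\big\|\cM(y^*p\cdot(x-a))-\lambda p(\theta_V)(\theta_V-a)\big\|\le\delta\big(|p(a)|+|p|_a\big)
\end{equation}
for all $a\in V$ with $\|a-\theta_V\|\le h/100$ and all polynomials $p$ on $V$ of degree at most $j$.
\end{Proposition}

The last proposition is deterministic. It does not assert that the computed $y$ is close to $y^*$.

\begin{Proposition}[Contraction]\label{prop:contract}
Suppose $\lambda\in[0.88,1]$ and the conclusion of Proposition~\ref{prop:instr} holds. If $\rho=\|a-\theta_V\|\le h/100$, then one update in Step 4 produces a point within $\rho/2+3\delta$ of $\theta_V$.
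\end{Proposition}

\appendix

\section{Proofs in Section~\ref{sec:main}}

\subsection{Proof of Theorem~\ref{thm:main}}

In each run, the pilot in Step 4 starts within $C_0\emax=h/100$ of $\theta_V$ with high probability. For large $C_*$, the hypothesis $r\le\emax$ gives $6\delta\le h/100$. By Propositions~\ref{prop:filter}--\ref{prop:contract}, all iterates stay within $h/100$ of $\theta_V$. The last one is within $h/n+6\delta\le7\delta$. The least squares step then gives $\|\Pi_{V^{(t)}}(\wh\theta-\theta)\|\le10\delta$ for $t=1,2$.

It remains to recover a vector $z$ from these two projections. Each run uses $1+j(2j+1)\le4j^2$ matrices, so the two runs together have at most $d/50$ rows. With high probability the stacked Gaussian matrix has condition number at most $2$. Then $\|u_1\|\le2\|u_1-u_2\|$ whenever $u_t\in U^{(t)}$. Taking $u_t=\Pi_{U^{(t)}}z$ yields
\[
\|z\|\le3\|\Pi_{V^{(1)}}z\|+2\|\Pi_{V^{(2)}}z\|.
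\]
Hence $\|\wh\theta-\theta\|\le50\delta\le r$. The total failure probability is at most $Ce^{-L}=C\alpha/n\le\alpha$. \qed

\subsection{Proofs of Corollaries~\ref{cor:cs} and~\ref{cor:adv}}

Consider a ball $B(\theta_0,\sigma)$ with $\sigma\ge K\emax$. The density of the uniform distribution on it is at most $\Gamma(d/2+1)(2e/d)^{d/2}\le2\sqrt d$ times that of $N(\theta_0,\sigma^2I_d/d)$. By version (a) of Theorem~\ref{thm:main}, the non-coverage probability averaged over the ball is at most $\alpha\eta$. Markov's inequality gives Corollary~\ref{cor:cs}.

For Corollary~\ref{cor:adv}, let $Y_1,\dots,Y_{n'}$ be the adversary's observations. Put $\theta_0=\bar Y$ and $\xi=\theta-\bar Y\sim N(0,I_d/n')$. By equivariance, $Q$ is the translate by $\theta_0$ of a distribution $Q_0$ determined by the residuals $Y_i-\bar Y$ and the adversary's own randomness. These are independent of $\xi$. Conditioning on them gives version (b) with $\sigma^2=d/n'$. \qed

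\subsection{Proof of Theorem~\ref{thm:lower}}

For (i), draw $\theta_0\sim N(0,I_d)$. The posterior of $\theta$ is Gaussian with covariance at least $I_d/(n+1)$. Anderson's inequality gives the claim on average over $\theta_0$, and hence for some $\theta_0$.

For (ii), let $\varphi_\mu$ be the density of $N(\mu,I_d)$. Take $\mu_1=0$ and $\mu_2=\epsilon e_1$, and let $f=\gamma\min(\varphi_{\mu_1},\varphi_{\mu_2})$, with $\gamma$ chosen so that $\int f=(1-2\epsilon)/(1-\epsilon)$. Since $\int\min(\varphi_{\mu_1},\varphi_{\mu_2})\ge1-0.4\epsilon$, we have
\[
\gamma\le\frac{1-\epsilon}{1-0.4\epsilon}\le e^{-0.6\epsilon}.
\]
Let $\theta_t=\mu_t+\xi_t$ for independent perturbations $\xi_1,\xi_2$. Let $Q_t$ be the distribution with density proportional to $(\varphi_{\theta_t}-f)_+$. Define
\[
P_1=(1-\epsilon)N(\theta_1,I_d)+\epsilon Q_2,\qquad P_2=(1-\epsilon)N(\theta_2,I_d)+\epsilon Q_1 .
\]
In each mixture, the contamination is independent of the perturbation of the inliers.

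With probability at least $0.98$, both $\|\xi_t\|\le10\sigma$. On this event, $\|\theta_1-\theta_2\|>\epsilon/2$ and $\|\xi_t\|^2/2\le0.1\epsilon$. Therefore
\[
\omega_t:=\int(f-\varphi_{\theta_t})_+\le\bbP_Z\big(\ip{\xi_t,Z}<\|\xi_t\|^2/2-0.6\epsilon\big)\le e^{-\epsilon^2/(800\sigma^2)}\le n^{-12}.
\]
Because $\int(\varphi_{\theta_t}-f)=\epsilon/(1-\epsilon)$, the density of $\epsilon Q_t$ is within $2\omega_t$ of $(1-\epsilon)(\varphi_{\theta_t}-f)$ in $L^1$. So both $P_1$ and $P_2$ are within $2n^{-12}$ in $L^1$ of $(1-\epsilon)(\varphi_{\theta_1}+\varphi_{\theta_2}-f)$. Their $n$-fold products are within $2n^{-11}<0.001$ in total variation.

On this event, the two probabilities $P_t^{\otimes n}(\|\wh\theta-\theta_t\|\ge\epsilon/4)$ sum to at least $0.999$. One of them therefore has expectation at least $0.48$. Fixing a suitable value of the other perturbation fixes the contamination, and proves (ii). \qed

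\section{Proofs in Section~\ref{sec:alg}}

\subsection{Proof of Proposition~\ref{prop:filter}}

With high probability, all of the following hold:
\begin{itemize}
\item $|O|\le0.06n$, $\|\xi\|\le2\sigma$, and $\|Z_i\|\le2\sqrt d$ for all $i\in I$;
\item every matrix in Step 1 has norm at most $C$, and $\|G_0x_i\|\ge\|x_i\|/2$ for all $i$;
\item every pilot $c_m$ is within $C_0\emax$ of $\Pi_{U_m}\theta$.
\end{itemize}
The last item holds because, given $\xi$ and $U_m$, the projected data follow Huber's model. Put $e_m=\Pi_{U_m}\theta_0-c_m$ and $e_m'=\Pi_{U_m}\theta-c_m$. Both have norm at most $C$. Since $\cG_mH_m(x)$ depends only on $\Pi_{U_m}x$, the features at level $m$ are
\begin{equation}\label{eq:features}
\phi_i=\cG_mH_m(Z_i+e_m')\quad(i\in I),\qquad\phi_i=\cG_mH_m(x_i+e_m)\quad(i\in O).
\end{equation}
Similarly, for large $C_1$, Step 2 keeps every inlier, and every outlier it keeps has $\|x_i\|\le C\sqrt d$.

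\medskip\noindent\textbf{The inliers.}
Apply Lemma~\ref{lem:rosenthal} to $M_i=H_s(Z_i)H_s(Z_i)^\top$ for $s\le2j$, viewing tensors as vectors. By \eqref{eq:H1} and the equivalence of moments, $\|\bbE M_i\|\le C$ and $\kappa\le Cd^s$. Hence $\|\frac1n\sum_{i\in I}M_i\|\lesssim1+d^s/n$. The shift formula \eqref{eq:H2} and \eqref{eq:features} now give
\[
\Big\|\frac1n\sum_{i\in I}\phi_i\phi_i^\top\Big\|\le\tau_m
\]
for large $C_2$. In each pass of Step 3, $\sum_{i\in I}w_is_i\le n\tau_m$ while $\sum_iw_is_i>2n\tau_m$. So the inliers lose less weight than the outliers. In total they lose at most $|O|$, and $\lambda\ge0.88$.

\medskip\noindent\textbf{The outliers.}
Let $w^{(m)}$ be the weights after level $m$, with $w^{(0)}$ from Step 2. We bound $R_m(w^{(m)})$ by induction; monotonicity then gives the claim for the final weights. Clearly $R_0\le1$.

Fix $m\ge1$ and put $R=\max_{s<m}R_s(w^{(m-1)})$, so that $R\lesssim1+\sqrt{d^{m-1}/n}$. For $z\in\bbR^O$ define
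\[
F(z)=\sum_{i\in O}z_i\sqrt{w_i^{(m-1)}/n}\;H_m(x_i).
\]
Neither $F$ nor $R$ depends on the matrices of level $m$. For $g\in\bbR^d$, the contraction formula \eqref{eq:H3} gives
\[
\|F(z)(g)\|_F\le CR\,\|z\|\Big(\max_{i\in O:\,w_i^{(0)}>0}|\ip{g,x_i}|+\|g\|\Big).
\]
For standard Gaussian $g$, the square of the bracket has expectation at most $CdL$.

Now apply Lemma~\ref{lem:sketch} successively to $G_{m,1},\dots,G_{m,m}$. At step $b$, condition on everything drawn before $G_{m,b}$. Use the map obtained from $F$ by applying $G_{m,1},\dots,G_{m,b-1}$ to the first $b-1$ modes, with mode $b$ indexing the rows. The earlier matrices have norm at most $C$, so $\Lambda^2\le CR^2dL$ at every step. Since $k\ge d/C$, with high probability
\begin{equation}\label{eq:transfer}
\|F(z)\|_F\lesssim\|\cG_mF(z)\|_F+R\|z\|\qquad\text{simultaneously for all }z.
\end{equation}

Because \eqref{eq:transfer} is uniform, it applies to vectors chosen after level $m$. Given a unit vector $z'\in\bbR^O$, take $z_i=z_i'(w_i^{(m)}/w_i^{(m-1)})^{1/2}$, with $0/0=0$. Then $\|z\|\le1$ and
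\[
F(z)=\sum_{i\in O}z_i'\sqrt{w_i^{(m)}/n}\;H_m(x_i).
\]
The stopping rule of Step 3 gives $\|\sum_{i\in O}z_i'(w_i^{(m)}/n)^{1/2}\phi_i\|_F\le\sqrt{2\tau_m}$. By \eqref{eq:features} and \eqref{eq:H2}, this sum differs from $\cG_mF(z)$ by terms of degree less than $m$, of total norm at most $CR$. Hence $\|F(z)\|_F\lesssim\sqrt{\tau_m}+R$. By duality, the supremum of the left side over $z'$ is $R_m(w^{(m)})$. This completes the induction. \qed

\subsection{Proof of Proposition~\ref{prop:instr}}

Let $\cF$ be generated by the sets $I$ and $O$, the vectors $(x_i)_{i\in O}$, the matrices of Step 1, the randomness of the pilots $c_m$, and the projections $\Pi_U\xi$ and $(\Pi_UZ_i)_{i\in I}$. In both versions of the model, the vectors $\Pi_UX_i$ are $\cF$-measurable. So are the weights, and so is the event in Proposition~\ref{prop:filter}. Condition on $\cF$ and work on that event. Then $\Pi_V\xi$ and $(\Pi_VZ_i)_{i\in I}$ are independent Gaussian vectors.

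Split $V$ into $\cF$-measurable orthogonal subspaces $V_1,\dots,V_j$, each of dimension at least $d/(2j)$. Write $\Pi_{V_b}\xi=\sigma g_b/\sqrt d$, where the $g_b$ are independent standard Gaussians in the $V_b$. Define
\[
\beta_b=\Pi_{V_b}\xi/\|\Pi_{V_b}\xi\|^2 .
\]
With high probability, $\|\Pi_V\xi\|\le2\sigma$ and $\|\Pi_{V_b}\xi\|\ge\sigma/(2\sqrt j)$ for all $b$. Then $\|\beta_b\|\le2\sqrt j/\sigma$, and $\beta_b$ is $g_b$ times a scalar of size at most $C/(\sigma\sqrt d)$. Since $\ip{\beta_b,\xi}=1$, we have two expressions for $y^*$:
\begin{equation}\label{eq:twoforms}
y^*(x)=\prod_{b=1}^j\big(1+\ip{\beta_b,x-\theta_V}\big)=\prod_{b=1}^j\ip{\beta_b,x-\Pi_V\theta_0}.
\end{equation}

Let $[p]$ be the sum of the Frobenius norms of the Taylor coefficients of $p$ at $\theta_V$. Moving the base point by a distance at most $C$ changes this quantity by at most a factor $C$. We will show that, for all $p$ of degree at most $j$ and $q$ of degree at most one,
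\begin{equation}\label{eq:goal}
|\cM(y^*pq)-\lambda p(\theta_V)q(\theta_V)|\lesssim\sigma^{-j}\Delta\,[p]\,[q].
\end{equation}
This implies \eqref{eq:instr}: take $q=\ip{v,x-a}$ with $\|v\|=1$, and use $[p]\le C\sigma^{-j}(|p(a)|+|p|_a)$.

\medskip\noindent\textbf{The outliers.}
Let $T_m=\frac1n\sum_{i\in O}w_iH_m(x_i)$, which is $\cF$-measurable. Expand $p$ and $q$ at $\Pi_V\theta_0$ and use the second form in \eqref{eq:twoforms}. The outliers contribute
\[
\sum_{s\le j,\ t\le1}\ip{T_{j+s+t},\ \beta_1\otimes\dots\otimes\beta_j\otimes p_s\otimes q_t}
\]
to $\cM(y^*pq)$. We first bound the flattenings of $T_m$. Let $S,S'$ be symmetric tensors of orders $u,v\le2j$ with unit Frobenius norm. Apply the product formula \eqref{eq:H4} to $\ip{S,x^{\otimes u}}$ and $\ip{S',x^{\otimes v}}$. Each entry of $\nabla^l\ip{S,H_u(x)}$ is a constant times the inner product of a slice of $S$ with $H_{u-l}(x)$. Summing over slices and applying Cauchy--Schwarz gives
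\[
\|T_{u+v}\|_{u|v}\le C\max_{u'\le u}R_{u'}(w)\ \max_{v'\le v}R_{v'}(w).
\]
If also $u+v\le2j+1$, then $\min(u,v)\le j$. As $n\ge d^j$, Proposition~\ref{prop:filter} yields
\begin{equation}\label{eq:flat}
\|T_{u+v}\|_{u|v}\lesssim1+d^j/\sqrt n .
\end{equation}

Next, let $T$ be any fixed symmetric tensor of order $u+v+1$. Expand $g_b$ in an orthonormal basis $(e_l)$ of $V_b$, and apply Lemma~\ref{lem:rosenthal} to the $d^u\times d^v$ matrices $\ip{g_b,e_l}T(e_l)$. The two variance terms are at most $\|T\|_{u|v+1}^2$ and $\|T\|_{u+1|v}^2$, and either of these also bounds $\kappa^2$. So with high probability
\[
\|T(g_b)\|_{u|v}\lesssim\max\big(\|T\|_{u|v+1},\ \|T\|_{u+1|v}\big).
\]
Apply this to $g_1,\dots,g_j$ in turn, each time to all of the boundedly many flattenings. With \eqref{eq:flat}, we obtain
\[
\|T_{j+s+t}(g_1,\dots,g_j)\|_{s|t}\lesssim\max_{0\le b\le j}\|T_{j+s+t}\|_{s+b\,|\,t+j-b}\lesssim1+d^j/\sqrt n .
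\]
Replacing the $g_b$ by the $\beta_b$ multiplies this by at most $C(\sigma\sqrt d)^{-j}$. The outliers' contribution is therefore $\lesssim\sigma^{-j}\Delta[p][q]$, uniformly in $p$ and $q$.

\medskip\noindent\textbf{The inliers.}
Condition also on $\xi$. Expand $p$ and $q$ at $\theta_V$ and use the first form in \eqref{eq:twoforms}. For $J\subseteq\{1,\dots,j\}$, put $\beta_J=\bigotimes_{b\in J}\beta_b$, so that $\|\beta_J\|_F\le C\sigma^{-j}$. The inliers contribute
\[
\sum_{J,\ s\le j,\ t\le1}\ \frac1n\sum_{i\in I}w_i\ip{H_{|J|+s+t}(\Pi_VZ_i),\ \beta_J\otimes p_s\otimes q_t},
\]
where the Hermite tensors are those of $V$. The term with $|J|+s+t=0$ is $\lambda p(\theta_V)q(\theta_V)$.

For any other term, let $M_i$ be $w_iH_{|J|+s+t}(\Pi_VZ_i)$ contracted with $\beta_J/\|\beta_J\|_F$, viewed as a $d^s\times d^t$ matrix. These matrices are independent and have mean zero. By \eqref{eq:H1},
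\[
\|\bbE M_iM_i^\top\|\le Cd^t,\qquad\|\bbE M_i^\top M_i\|\le Cd^s,\qquad\bbE\|M_i\|^2\le Cd^{s+t}.
\]
Lemma~\ref{lem:rosenthal} gives $\|\frac1n\sum_iM_i\|\lesssim\sqrt{d^j/n}+d^{(j+1)/2}/n\le2\Delta$. This proves \eqref{eq:goal}. \qed

\subsection{Proof of Proposition~\ref{prop:contract}}

For any $p$ of degree at most $j$, Cauchy--Schwarz gives
\begin{equation}\label{eq:lip}
|p(\theta_V)-p(a)|\le|p|_a\Big(\sum_{s\ge1}(\rho/h)^{2s}\Big)^{1/2}\le|p|_a/50 .
\end{equation}
Expand the product defining $y^*$ at $a$. Since $h\|\beta_b\|\le1/(20j)$ and $\rho\le h/100$,
\[
|y^*(a)-1|+|y^*|_a\le\Big(1+\frac{1.01}{20j}\Big)^j-1\le0.06 .
\]
So $y^*/y^*(a)$ is feasible in Step 4. By \eqref{eq:instr} and \eqref{eq:lip}, its objective value is at most $(\rho/50+\delta)/0.94$. As $1/n\le\delta$, the computed polynomial $y$ satisfies $\Psi_a(y)\le0.03\rho+2.1\delta$.

Let $u=\cM(y\cdot(x-a))$ be the update. We evaluate $\cM(y^*y\cdot(x-a))$ in two ways. The definition of $\Psi_a$, with $p=y^*-y^*(a)$, gives
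\[
\|\cM(y^*y\cdot(x-a))-y^*(a)u\|\le0.06\,\Psi_a(y)\le0.002\rho+0.2\delta .
\]
Inequality \eqref{eq:instr}, with $p=y$, gives
\[
\|\cM(y^*y\cdot(x-a))-\lambda y(\theta_V)(\theta_V-a)\|\le2\delta .
\]
Therefore $\|u-\gamma(\theta_V-a)\|\le0.003\rho+3\delta$, where $\gamma=\lambda y(\theta_V)/y^*(a)$. By \eqref{eq:lip}, $y(\theta_V)\in[0.98,1.02]$, and hence $\gamma\in[0.8,1.1]$. We conclude that
\[
\|a+u-\theta_V\|\le0.203\rho+3\delta\le\rho/2+3\delta. \tag*{\qed}
\]

\section{Additional Lemmas}

The following standard identities come from the generating function
\[
\sum_{m\ge0}\ip{t^{\otimes m},H_m(x)}/m!=\exp\big(\ip{t,x}-\|t\|^2/2\big).
\]
For $m\ge1$, with $H_{-1}=0$, and for polynomials $p$ and $q$,
\begin{align}
&\bbE H_m(Z)=0,\qquad\bbE\ip{S,H_m(Z)}^2\le m!\,\|S\|_F^2,\label{eq:H1}\\
&H_m(x+e)=\sum_{s=0}^m\binom ms\Sym\big(e^{\otimes(m-s)}\otimes H_s(x)\big),\label{eq:H2}\\
&H_m(x)(g)=\ip{g,x}H_{m-1}(x)-(m-1)\Sym\big(g\otimes H_{m-2}(x)\big),\label{eq:H3}\\
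&(pq)^\sharp=\sum_{l\ge0}\frac{(-1)^l}{l!}\ip{\nabla^lp^\sharp,\nabla^lq^\sharp}.\label{eq:H4}
\end{align}
We also use the equivalence of moments \cite[Section 3.2]{LT}. If $M$ is a polynomial of degree at most $C$ in a Gaussian vector, with values in a normed space, then $(\bbE\|M\|^q)^{1/q}\le C'q^{C'}\,\bbE\|M\|$ for all $q\ge1$, where $C'$ depends only on $C$.

\begin{Lemma}\label{lem:rosenthal}
Let $M_1,\dots,M_N$ be independent random matrices, each a polynomial of degree at most $C$ in a Gaussian vector. Suppose $N$ and the dimensions are at most $n^C$. Put
\[
\kappa^2=\max_i\bbE\|M_i\|^2,\qquad v=\max\Big(\Big\|\sum_i\bbE M_iM_i^\top\Big\|,\ \Big\|\sum_i\bbE M_i^\top M_i\Big\|\Big).
\]
With high probability, $\|\sum_i(M_i-\bbE M_i)\|\lesssim\sqrt v+\kappa$. If the $M_i$ are positive semidefinite, then $v\le CN\kappa\max_i\|\bbE M_i\|$.
\end{Lemma}

\begin{proof}
We use the matrix Rosenthal inequality \cite[Theorem A.1]{CGT}. For independent, symmetrically distributed, self-adjoint $D\times D$ matrices $Y_i$, and $q\ge2\log D$ with $D\ge3$, it states that
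\[
\Big(\bbE\Big\|\sum_iY_i\Big\|^q\Big)^{1/q}\le\sqrt{eq}\,\Big\|\sum_i\bbE Y_i^2\Big\|^{1/2}+2eq\,\big(\bbE\max_i\|Y_i\|^q\big)^{1/q}.
\]
Symmetrize with random signs, pass to self-adjoint dilations, and take $q=CL$. By the equivalence of moments, the last term is $\lesssim N^{1/q}\kappa\le C\kappa$. Markov's inequality gives the first claim. For the second, if $M\succeq0$ and $x$ is a unit vector, then
\[
\bbE\,x^\top M^2x\le\bbE\big[\|M\|\,x^\top Mx\big]\le\kappa\big(\bbE(x^\top Mx)^2\big)^{1/2}\le C\kappa\,\bbE\,x^\top Mx. \qedhere
\]
\end{proof}

\begin{Lemma}\label{lem:sketch}
Let $F$ be a fixed linear map from $\bbR^{N}$, $N\le n$, to matrices with $d$ rows. Let $G$ be a $k\times d$ matrix with i.i.d.\ $N(0,1/k)$ entries, where $k\le n$. Put
\[
\Lambda^2=\bbE\sup_{\|z\|\le1}\|F(z)^\top g\|^2,\qquad g\sim N(0,I_d).
\]
With high probability, for all $z\in\bbR^N$,
\[
\|F(z)\|_F^2\le2\|GF(z)\|_F^2+CL^C\Lambda^2\|z\|^2/k .
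\]
\end{Lemma}

\begin{proof}
Assume $\Lambda>0$. Write the rows of $G$ as $g_l/\sqrt k$. Let $Y_l$ be the positive semidefinite matrix with $z^\top Y_lz=\|F(z)^\top g_l\|^2$, and let $\Sigma=\bbE Y_l$. Then
\[
z^\top\Sigma z=\|F(z)\|_F^2,\qquad z^\top\Big(\frac1k\sum_lY_l\Big)z=\|GF(z)\|_F^2 .
\]
For $\mu>0$, put $M_l=(\Sigma+\mu I)^{-1/2}Y_l(\Sigma+\mu I)^{-1/2}$. We have $\|\bbE M_l\|\le1$, and $\kappa\le C\Lambda^2/\mu$ by the equivalence of moments. Lemma~\ref{lem:rosenthal} gives
\[
\Big\|\frac1k\sum_l(M_l-\bbE M_l)\Big\|\lesssim\sqrt{\frac{\Lambda^2}{k\mu}}+\frac{\Lambda^2}{k\mu}.
\]
For $\mu=CL^C\Lambda^2/k$ with $C$ large, the left side is at most $1/2$. Then $\frac1k\sum_lY_l\succeq\Sigma-\frac12(\Sigma+\mu I)$, which is the claim.
\end{proof}

\end{document}
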